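\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,tcolorbox,hyperref}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{open}{Open Problem}
\newenvironment{highlight}{\begin{tcolorbox}[arc=0pt,boxrule=1pt]}{\end{tcolorbox}}

\title{New Lower Bounds for Beating Greedy Matching\\ via Parity Gadgets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the cost of beating the $\frac12$-approximation that a greedy matching provides. In a single pass over a stream of edges, near-linear space is known to be insufficient. However, all known space lower bounds for constant approximation ratios stop at $n^{1+\Omega(1/\log\log n)}$, because they rest on one construction of Ruzsa--Szemer\'edi (RS) graphs from 2002. We go past this bound for every ratio above one half.

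Our main tool is an object that we call a \emph{parity gadget}, which we show can be built from an arbitrary RS graph. For every constant $\epsilon>0$ we obtain the following.
\begin{itemize}
\item Every single-pass $(\frac12+\epsilon)$-approximation algorithm needs $n^{1+2^{-O(\log^* n)}}$ bits of space. This exceeds $n^{1+1/\log\log\cdots\log n}$ for any fixed number of logarithms.
\item Any RS graph with $t$ induced matchings of linear size yields an $\Omega(nt)$ space lower bound for the same problem, on polynomially larger graphs.
\item Consequently, either greedy is optimal among all single-pass algorithms with $n^{1+o(1)}$ space, or a $(1-\epsilon)$-approximate matching of a \emph{fully dynamic} graph can be maintained in $n^{o(1)}$ update time.
\end{itemize}
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A maximal matching has at least half as many edges as a maximum one, and it is cheap to find in almost every model of computation. Doing better by a constant is often much harder. Two prominent examples are \emph{fully dynamic} graphs, where edges are inserted and deleted and the cost is the update time, and \emph{graph streams}, where edges arrive once and the cost is the space.

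Throughout, $n$ is the number of vertices. A matching is \emph{$\alpha$-approximate} if its size is at least $\alpha$ times the maximum.

In dynamic graphs, a maximal matching can be maintained very efficiently \cite{BGS11,Sol16}. Behnezhad and Khanna \cite{BK22} gave a hierarchy of sparsifiers that interpolates between this regime and near-optimal matchings. It achieves ratio $\frac12+\Omega_\delta(1)$ in $\widetilde O(n^\delta)$ update time, and they asked whether some fixed ratio above $\frac12$ is possible in $n^{o(1)}$ update time. Later work tied this question to \emph{Ruzsa--Szemer\'edi (RS) graphs} \cite{RS78}, whose edges split into many large induced matchings. If RS graphs with linear-size matchings are sparse, then even ratio $1-\epsilon$ is possible in $n^{o(1)}$ update time \cite{BG24,AKK25,Pra25}.

In streams, RS graphs are the source of the lower bounds. Ratios above $\frac23$ \cite{GKK12}, $1-\frac1e$ \cite{Kap13} and $\frac{1}{1+\ln 2}$ \cite{Kap21} were successively ruled out for near-linear space. Assadi, Jiang and Xiang \cite{AJX26a,AJX26b} recently ruled out every ratio above $\frac12$. On the algorithmic side, the known algorithms that beat $\frac12$ use $n^{2-o(1)}$ space \cite{ABKL23}.

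These lower bounds share two limitations. First, they all use the RS graphs of Fischer et al.\ \cite{FLN02}, which have $n^{\Omega(1/\log\log n)}$ induced matchings, so none goes past space $n^{1+\Omega(1/\log\log n)}$. Second, the bounds below $\frac23$ use the geometry of that particular construction, so a denser RS graph would not by itself improve them. We remove both limitations. Our main result is the following.

\begin{highlight}
\begin{theorem}\label{thm:main}
For every $\epsilon>0$ there is a constant $C$ such that, for all sufficiently large $n$, every randomized single-pass streaming algorithm that finds a $(\frac12+\epsilon)$-approximate matching of an $n$-vertex bipartite graph with probability at least $2/3$ uses at least
\[
n^{1+2^{-C\log^* n}}\quad\text{bits of space.}
\]
\end{theorem}
\end{highlight}

Table~\ref{tab} compares this with earlier work. The theorem combines two results. Call a graph an \emph{$(N,\rho,t)$-RS graph} if it has $N$ vertices and its edges split into $t$ induced matchings, each covering $\rho N>0$ vertices. The first result is a reduction that accepts any such graph.

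\begin{theorem}\label{thm:reduction}
For every $\epsilon>0$ there is a constant $C$ with the following property. Suppose an $(N,\rho,t)$-RS graph exists with $\rho\le\frac12$ and $t\ge C$. Then for every $n\ge N^{\rho^{-C}}$, every algorithm as in Theorem~\ref{thm:main} uses at least $nt/C$ bits of space.
\end{theorem}

The reduction tolerates a slowly vanishing $\rho$. The second result supplies graphs in that regime.

\begin{theorem}\label{thm:rs}
For every sufficiently large $m$ there is an $(N,\rho,t)$-RS graph with
\[
t\ge 2^m,\qquad \log N\le m\cdot 2^{O(\log^* m)},\qquad 2^{-O(\log^* m)}\le\rho\le\tfrac12 .
\]
\end{theorem}

Theorem~\ref{thm:reduction} also connects the streaming question to the dynamic one.

\begin{corollary}\label{cor:dichotomy}
At least one of the following holds.
\begin{enumerate}[label=$(\roman*)$,itemsep=0pt]
\item For every $\epsilon>0$, a $(1-\epsilon)$-approximate matching of a fully dynamic graph can be maintained in $n^{o(1)}$ amortized update time.
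\item For every $\epsilon>0$ there is $\delta>0$ such that every single-pass $(\frac12+\epsilon)$-approximation algorithm uses $n^{1+\delta}$ bits of space for infinitely many $n$.
\end{enumerate}
\end{corollary}

So beating $\frac12$ in a stream with $n^{1+o(1)}$ space would answer the question of \cite{BK22} with ratio arbitrarily close to $1$. We do not settle that question: we prove no lower bound on update time, and the gain in the exponent in Theorem~\ref{thm:main} still tends to zero.

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l|l|}
\hline
Ratios above & Space lower bound & Source\\ \hline
$2/3$ & $n^{1+\Omega(1/\log\log n)}$ & \cite{GKK12}\\ \hline
$1/(1+\ln 2)$ & $n^{1+\Omega(1/\log\log n)}$ & \cite{Kap21}\\ \hline
$1/2$ & above $\widetilde O(n)$, via $n^{\Omega(1/\log\log n)}$ matchings & \cite{AJX26a,AJX26b}\\ \hline
$1/2$ & $n^{1+2^{-O(\log^* n)}}$ & \textbf{Theorem~\ref{thm:main}}\\ \hline
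$1/2$ & $n^{1+\Omega(1)}$ if RS graphs are polynomially dense & \textbf{Theorem~\ref{thm:reduction}}\\ \hline
\end{tabular}
\caption{Single-pass space lower bounds for finding an approximate matching.}\label{tab}
\end{table}

\subsection{Overview of Techniques}

\paragraph{Parity gadgets.} An RS graph only says that certain pairs of sets span few edges. A lower bound at ratio $\frac12$ needs much more structure. For each direction $q$, almost every vertex should have a color, edges of direction $q$ should be able to flip that color, and all other edges should preserve it. We obtain this from any RS graph in two steps. A product of the graph, with one flag added to each coordinate, lets us create a ``cell'' that belongs to a set $B_u$ and avoids $B_q$ for most other $q$. Such a cell is far from uniformly distributed, so we hide it among many random cells. The color is the parity of the number of cells in $B_q$.

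\paragraph{The hard instance.} We use the colors to drive the random walks of Assadi, Jiang and Xiang \cite{AJX26b}. The idea of pairing walks at complementary maxima, with random delays, is theirs. We include a short version of it. The final step, which attaches pendant edges to a vertex cover and applies an information bound, follows \cite{GKK12,AJX26a}.

\paragraph{Denser RS graphs.} As in \cite{FLN02}, a direction is a codeword, an edge shifts a vector along that codeword, and the sets of a matching are defined by inner products. Each coordinate then needs about $\log m$ digits to hide the shift, and this is the source of the $\log\log n$ loss. We split the codeword into rows and let consecutive rows use overlapping windows of the same digits, in the spirit of the digit expansions in \cite{Beh46,AMS12}. This shares the cost among the rows, but only the first row in which two directions differ can be tested. We therefore cancel the shift on a hidden sample of coordinates. A passing test forces many errors in that sample. An error-correcting code spreads these errors across rows, and we recurse with exponentially fewer rows. There are $O(\log^* m)$ levels, each losing a constant factor.

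\subsection{Organization}

Section~\ref{sec:prelim} collects notation and tools. Section~\ref{sec:gadget} introduces parity gadgets. Section~\ref{sec:lower} proves Theorem~\ref{thm:reduction} and derives Theorem~\ref{thm:main} and Corollary~\ref{cor:dichotomy}. Section~\ref{sec:rs}, which is independent of Sections~\ref{sec:gadget} and~\ref{sec:lower}, proves Theorem~\ref{thm:rs}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.} We write $[k]=\{1,\dots,k\}$, and $\mu(G)$ for the maximum matching size of $G$. Logarithms are to base $2$. For a string $\omega$, the strings $\omega_{<p}$ and $\omega_{\ge p}$ are its prefix and suffix. A matching is \emph{induced} if its endpoints span no other edge. Deleting edges from the matchings of an RS graph keeps them induced. We call this \emph{trimming}.

\paragraph{Streaming model.} The edges of a simple graph arrive one at a time. The algorithm has unlimited time and free randomness, and it produces its output after the last edge. It succeeds if the output is a sufficiently large matching of the input graph.

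\paragraph{Tools.} The first tool is needed only for Corollary~\ref{cor:dichotomy}.

\begin{proposition}[\cite{AKK25,Pra25}]\label{prop:dynamic}
Suppose that for every constant $\rho_0>0$, all $(N,\rho,t)$-RS graphs with $\rho\ge\rho_0$ have $t=N^{o(1)}$. Then for every constant $\epsilon>0$, a randomized algorithm maintains a $(1-\epsilon)$-approximate matching of a fully dynamic graph in $n^{o(1)}$ amortized update time.
\end{proposition}

The next two are the Gilbert--Varshamov bound and a standard form of Fano's inequality.

\begin{proposition}\label{prop:code}
For every $k$ there is an encoding $\{\pm1\}^k\to\{\pm1\}^{8k}$ under which distinct strings differ in at least a quarter of the positions.
\end{proposition}

\begin{proposition}\label{prop:fano}
Suppose an event about random variables $(Z,O)$ would have probability at most $2^{-k}$ if $Z$ and $O$ were independent with the same marginals. Then its actual probability is at most $(I(Z;O)+1)/k$.
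\end{proposition}

We also use graphs with vertex weights $w(v)\ge0$. A \emph{fractional matching} gives nonnegative values to the edges, with total at most $w(v)$ at each vertex $v$. The \emph{$n_0$-blow-up} replaces $v$ by $\lceil n_0w(v)\rceil$ copies and each edge by a complete bipartite graph. Integrality of the bipartite matching polytope gives the following.

\begin{observation}\label{obs:blowup}
If a weighted bipartite graph has a fractional matching of value $\varphi$, then its $n_0$-blow-up has a matching of size at least $n_0\varphi$ that uses only copies of edges in the support.
\end{observation}

\section{Parity Gadgets}\label{sec:gadget}

\begin{highlight}
\begin{definition}[\textbf{Parity gadget}]\label{def:gadget}
A parity gadget with $t$ directions and error $\gamma$ consists of finite probability spaces $X$ and $Y$, colorings $\chi_q:X\to\{0,1,\bot\}$ and $\psi_q:Y\to\{0,1\}$ for $q\in[t]$, and maps $f_{u,s}:X\to Y$ for $u\in[t]$ and $s\in\{0,1\}$, such that for all $q,u,s$:
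\begin{enumerate}[label=$(\roman*)$,itemsep=0pt]
\item If $\chi_q(x)\ne\bot$, then $\psi_q(f_{u,s}(x))=\chi_q(x)\oplus(s\cdot\one[q=u])$.
\item $\Pr_x[\chi_q(x)=\bot]\le\gamma$.
\item The law of $f_{u,s}(x)$ is within total variation distance $\gamma$ of the law of $Y$.
\end{enumerate}
\end{definition}
\end{highlight}

\begin{lemma}\label{lem:gadget}
For every $\gamma\in(0,1)$ there is $C_\gamma$ such that every $(N,\rho,t)$-RS graph with $\rho\le\frac12$ yields a parity gadget with $t$ directions, error $\gamma$, and $|X|,|Y|\le N^{\rho^{-C_\gamma}}$.
\end{lemma}

\begin{proof}
Let $V$ be the vertex set and $V_q$ the set of endpoints of the $q$-th matching. Let $\sigma_q:V\to V$ swap the endpoints of each edge of that matching and fix all other vertices. Put $\kappa=\ln(2/\gamma)$ and $r=\lceil\kappa/\rho\rceil$, so that $\kappa\le\rho r\le\kappa+1$.

\emph{Cells.} A cell is a sequence of $r$ pairs $(v_k,b_k)\in V\times\{0,1\}$. Let $\lambda$ be the distribution in which the $v_k$ are uniform, each flag $b_k$ is $1$ with probability $\rho$, and all these choices are independent. Define
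\[
B_q=\{\text{cells with } b_k=\one[v_k\in V_q]\text{ for all }k\},\qquad
\pi_u(v)=\big(\sigma_u(v_k),\one[v_k\in V_u]\big)_{k\in[r]}\quad(v\in V^r).
\]
Clearly $\pi_u(v)\in B_u$. We claim that
\begin{equation}\label{eq:cell}
\text{if $q\ne u$ and $v_k\in V_q$ for some $k$, then }\pi_u(v)\notin B_q.
\end{equation}
If $v_k\notin V_u$, the $k$-th pair is $(v_k,0)$, which violates the condition for $B_q$. If $v_k\in V_u$, the pair is $(\sigma_u(v_k),1)$. Here $\sigma_u(v_k)\notin V_q$, since otherwise an edge of the $u$-th matching would lie inside $V_q$. So the condition is again violated.

\emph{The gadget.} Let $Y$ consist of $L$ independent cells drawn from $\lambda$, with $L$ chosen below. Let $\psi_q(y)$ be the parity of the number of cells of $y$ in $B_q$. An element of $X$ is a triple $(y,i,v)$ of independent components, where $y\in Y$ and $i\in[L]$, $v\in V^r$ are uniform. Set $\chi_q(y,i,v)=\psi_q(y)$ if $y_i\notin B_q$ and some $v_k$ lies in $V_q$, and set it to $\bot$ otherwise. Let $f_{u,0}(y,i,v)=y$, and let $f_{u,1}(y,i,v)$ be $y$ with its $i$-th cell replaced by $\pi_u(v)$.

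Property $(i)$ follows from \eqref{eq:cell} and $\pi_u(v)\in B_u$. For $(ii)$, note that $\lambda(B_q)=(1-2\rho(1-\rho))^r\le(1-\rho)^r$. Thus $\bot$ has probability at most $2(1-\rho)^r\le\gamma$.

Property $(iii)$ is trivial for $s=0$, so let $s=1$. By Markov's inequality, $\pi_u(v)$ has more than $F=2(\kappa+1)/\gamma$ flags equal to $1$ with probability at most $\gamma/2$. Condition on this not happening. Since $\pi_u$ is injective, the density $g$ of $\pi_u(v)$ with respect to $\lambda$ is then at most
\[
2\rho^{-F}(1-\rho)^{-r}\le G:=2\rho^{-F}4^{\kappa+1}.
\]
The density of $f_{u,1}(x)$ with respect to $Y$ is $\frac1L\sum_i g(y_i)$, which has mean $1$ and variance at most $G/L$. For $L=\lceil G/\gamma^2\rceil$, the total variation distance is therefore at most $\gamma/2+\frac12\sqrt{G/L}\le\gamma$.

Finally, $r$ and $L$ are $\rho^{-O_\gamma(1)}$ and $|Y|\le|X|=(2N)^{rL}LN^r$.
\end{proof}

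\begin{remark}
Parity gadgets also give back RS graphs with $\rho$ close to $\frac12$. For each $q$, let $c_q$ be the likelier of the two colors under $\chi_q$. The edges $(x,f_{q,1}(x))$ with $\chi_q(x)=c_q$ support a fractional matching of value at least $\frac{1-\gamma}{2}-\gamma$, which we round by Observation~\ref{obs:blowup}. The resulting matchings are induced by property $(i)$. Together with Theorem~\ref{thm:rs}, this shows that the RS density governing the update times of \cite{BG24,AKK25} is at least $n^{2^{-O(\log^* n)}}$.
\end{remark}

\section{The Streaming Lower Bound}\label{sec:lower}

\subsection{Types and Walks}

Fix an odd height $H=2k+1$ and integers $D\le P$. A \emph{type} is a pair $(d,\omega)\in\{0,\dots,D-1\}\times\{0,1\}^P$. There are left types and right types.

The walk of a left type is at position $1$ at time $d$. At each time $p=d+1,\dots,P$ it moves up if $\omega_p=1$ and down otherwise, until it is absorbed at $0$ or $H$. The walk of a right type also starts at $1$, but moves down if $\omega_p=1$ and up otherwise. A type is \emph{low} if its walk is at $0$ at time $P$.

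A left type $(d,\omega)$ and a right type $(d',\omega')$ are \emph{opposed at time $p$} if $d,d'<p$ and their positions at time $p-1$ sum to $H$. This depends only on $d,d',\omega_{<p},\omega'_{<p}$. If they then receive the same bits, their positions continue to sum to $H$. This gives the following.

\begin{observation}\label{obs:opposed}
If two types are opposed at time $p$ and $\omega_{\ge p}=\omega'_{\ge p}$, then they are not both low.
\end{observation}

The next lemma is a variant of the construction in \cite{AJX26b}.

\begin{lemma}\label{lem:walk}
For all $k\ge1$ and $\delta\in(0,1)$ there are $D$ and $P$ such that:
\begin{enumerate}[label=$(\roman*)$,itemsep=0pt]
\item On each side, at most a $\frac1H+\delta$ fraction of the types are not low.
\item There is a matching $\Pi$ between low left types and low right types, with each pair opposed at some time, such that $|\Pi|\ge\big(\frac{2k}{(k+1)H}-\delta\big)D2^P$.
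\end{enumerate}
\end{lemma}

\begin{proof}
A simple random walk from $1$ is absorbed at $H$ with probability $1/H$. For $1\le j<H$, it is absorbed at $0$ with maximum exactly $j$ with probability $\frac1j-\frac1{j+1}$. Let $w_j$ be the probability that the latter happens within $\ell$ steps. Choose $\ell$ so large that absorption takes more than $\ell$ steps with probability at most $\delta/4$, and that $w_j\le w_{H-j}$ for all $j>k$. Let $D\ge4\ell/\delta$ and $P=D+\ell$. Part $(i)$ follows.

A type has \emph{class} $(j,\tau)$ if its walk reaches $0$ within $\ell$ steps of its start, has maximum $j$, and first attains $j$ at time $\tau$. For $\ell\le\tau<D$, exactly a $w_j/D$ fraction of the types on each side have this class. For each such $\tau$ and each $j>k$, match the left class $(j,\tau)$ into the right class $(H-j,\tau)$, and the right class $(j,\tau)$ into the left class $(H-j,\tau)$. No class is used twice, and these pairs are opposed at time $\tau+1$. Finally,
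\[
\frac{|\Pi|}{D2^P}=2\Big(1-\frac\ell D\Big)\sum_{j=k+1}^{2k}w_j\ge 2\Big(\frac1{k+1}-\frac1H\Big)-\delta=\frac{2k}{(k+1)H}-\delta.\qedhere
\]
\end{proof}

\subsection{The Hard Distribution}

Let $k,\delta,\gamma$ be constants depending only on $\epsilon$, to be fixed in Section~\ref{sec:analysis}. Take $D,P$ from Lemma~\ref{lem:walk} and a parity gadget with error $\gamma$ from Lemma~\ref{lem:gadget}. Choose disjoint sets $U_1,\dots,U_P\subseteq[t]$ of size $\lfloor t/P\rfloor$. Draw \emph{special directions} $q_p\in U_p$ uniformly and independently.

\paragraph{Vertices.} We first define a weighted bipartite graph $\Gamma$. A left vertex is a triple $(d,z,x)$ with $0\le d<D$, $z\in\{0,1\}^P$ and $x\in X^P$. Its weight is $\Pr[x]/(D2^P)$, under the product distribution. Its type is $(d,\omega)$, where
\[
\omega_j=z_j\oplus\bigoplus_{i\le j}\chi_{q_i}(x_j)
\]
and $\bot$ is read as $0$. We call the vertex, and $x$ itself, \emph{good} if $\chi_{q_i}(x_j)\ne\bot$ for all $i,j\in[P]$. Right vertices $(d,z,y)$ with $y\in Y^P$, their weights and their types are defined in the same way, with $\psi$ in place of $\chi$. For fixed $x$ or $y$, the map $z\mapsto\omega$ is a bijection.

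\paragraph{Edges.} For $p\in[P]$ and $u\in U_p$, we join $(d,z,x)$ to $(d',z',y)$ by an edge of \emph{phase} $p$ and \emph{direction} $u$ if:
\begin{enumerate}[label=(E\arabic*),itemsep=0pt]
\item there is a nonzero $s\in\{0,1\}^P$ with $y_j=f_{u,s_j}(x_j)$ and $\chi_u(x_j)\ne\bot$ for all $j$;
\item $z_{\ge p}=z'_{\ge p}$; and
\item the types of the two vertices are opposed at time $p$.
\end{enumerate}
The edges of phase $p$ depend only on $q_1,\dots,q_{p-1}$. Every edge has a unique direction, and hence a unique phase. Indeed, (E1) forces $\psi_u(y_j)\ne\chi_u(x_j)$ for some $j$, whereas a map of another direction would preserve this color. An edge is \emph{special} if its direction is one of the $q_p$.

\paragraph{The stream.} Let $n_0=\lfloor n/6\rfloor$. If $C$ is large enough and $n\ge N^{\rho^{-C}}$, then $\Gamma$ has at most $\gamma n_0$ vertices, so its $n_0$-blow-up has at most $3n_0$. Retain each edge of the blow-up independently with probability $1-\delta$, and present the retained edges phase by phase.

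Let $\mathcal C$ consist of the copies of all vertices that are not low and of all left vertices that are not good. Every vertex of the blow-up has a private partner vertex. At the end of the stream, present the edge from each vertex of $\mathcal C$ to its partner. After adding isolated vertices, we obtain a bipartite graph $G$ on $n$ vertices.

\subsection{Basic Properties of the Distribution}

\begin{claim}\label{cl:cover}
Every non-special edge of $G$ has an endpoint in $\mathcal C$. Moreover, $|\mathcal C|\le cn_0$, where $c=\frac2H+2\delta+P^2\gamma+\gamma$.
\end{claim}

\begin{proof}
The first statement is clear for partner edges. Consider a non-special edge of phase $p$ whose left endpoint is good. Its direction differs from every $q_i$, so $\psi_{q_i}(y_j)=\chi_{q_i}(x_j)$ for all $i,j$. By (E2), the two types have $\omega_{\ge p}=\omega'_{\ge p}$. By (E3) and Observation~\ref{obs:opposed}, one endpoint is not low.

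For the size, the vertices that are not low have weight at most $2/H+2\delta$. The left vertices that are not good have weight at most $P^2\gamma$. Rounding adds at most $\gamma n_0$ copies.
\end{proof}

\begin{claim}\label{cl:opt}
For every choice of the special directions, the blow-up has a matching that avoids $\mathcal C$ and has size at least $\varphi n_0$, where $\varphi=(1-P^2\gamma-P\gamma)\big(\frac{2k}{(k+1)H}-\delta\big)$.
\end{claim}

\begin{proof}
Take a pair of types $(d,\omega),(d',\omega')$ in $\Pi$, opposed at time $p$. Set $s_j=\omega_j\oplus\omega'_j$ for $j\ge p$ and $s_j=0$ for $j<p$. Both types are low, so $s\ne0$ by Observation~\ref{obs:opposed}.

For each good $x$, let $y_j=f_{q_p,s_j}(x_j)$. Let $(d,z,x)$ and $(d',z',y)$ be the unique vertices of the two given types with these last components. For $j\ge p$,
\[
\bigoplus_{i\le j}\psi_{q_i}(y_j)=s_j\oplus\bigoplus_{i\le j}\chi_{q_i}(x_j),
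\]
so $z_j=z'_j$. Hence the two vertices are joined by a special edge. Give this edge the weight of its left endpoint, and then decrease values at overloaded right vertices.

Bad values of $x$ have probability at most $P^2\gamma$. By property $(iii)$ of the gadget, the decrease is at most $P\gamma/(D2^P)$. So this pair of types contributes at least $(1-P^2\gamma-P\gamma)/(D2^P)$. Distinct pairs of $\Pi$ use disjoint sets of vertices, and Observation~\ref{obs:blowup} completes the proof.
\end{proof}

\subsection{The Space Bound}\label{sec:analysis}

\begin{claim}\label{cl:info}
Fix a deterministic algorithm with $S$ bits of space and a phase $p$. The probability that its output consists of edges of $G$ and contains at least $\gamma n_0$ edges of direction $q_p$ is at most
\[
\frac{S/|U_p|+1}{\delta\gamma n_0}.
\]
\end{claim}

\begin{proof}
Condition on $q_1,\dots,q_{p-1}$ and on the stream before phase $p$. For $u\in U_p$, let $Z_u$ record which edges of direction $u$ are retained. These variables are independent. The memory state $W$ after phase $p$ is a function of them, so $\sum_u I(Z_u;W)\le S$.

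The rest of the stream depends only on the special directions and on fresh coins. Thus, given $q_p=u$, the output $O$ depends on $Z_u$ only through $W$. If $O$ were independent of $Z_u$, the event in the claim would have probability at most $(1-\delta)^{\gamma n_0}\le2^{-\delta\gamma n_0}$. Proposition~\ref{prop:fano} bounds the actual probability by $(I(Z_u;W)+1)/(\delta\gamma n_0)$. Averaging over $u$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
We may assume $\epsilon\le\frac12$. Choose $k$ with $\frac{k+1}{2k+1}<\frac12+\epsilon$. Then choose $\delta$ small, which fixes $P$, and then $\gamma$ small, so that
\begin{equation}\label{eq:ratio}
\frac{c+P\gamma}{c+(1-2\delta)\varphi}<\frac12+\epsilon .
\end{equation}
This is possible because the left side tends to $\frac{k+1}{2k+1}$.

Suppose an algorithm uses $S<nt/C$ bits. Fix its randomness so that it succeeds with probability at least $2/3$ on our distribution. For $C$ large enough, Claim~\ref{cl:info} and a union bound over the phases show that, with probability at least $0.9$, its output is either invalid or has at most $P\gamma n_0$ special edges. In the second case, the output has size at most $|\mathcal C|+P\gamma n_0$ by Claim~\ref{cl:cover}.

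By a Chernoff bound, with probability at least $0.9$, at least $(1-2\delta)\varphi n_0$ edges of the matching of Claim~\ref{cl:opt} are retained. Adding the partner edges gives $\mu(G)\ge|\mathcal C|+(1-2\delta)\varphi n_0$.

The ratio of these two bounds increases with $|\mathcal C|\le cn_0$, so it is at most the left side of \eqref{eq:ratio}. The algorithm therefore fails with probability at least $0.8$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $C$ be as in Theorem~\ref{thm:reduction}. Apply Theorem~\ref{thm:rs} with $m=\lfloor2^{-C'\log^*n}\log n\rfloor$. For $C'$ large enough, $\rho^{-C}\log N\le\log n$. Theorem~\ref{thm:reduction} then gives a lower bound of $n2^m/C$, which has the stated form.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dichotomy}]
If the hypothesis of Proposition~\ref{prop:dynamic} holds, we get $(i)$. Otherwise, after trimming, there are constants $\rho_0,a>0$ and $(N,\rho,t)$-RS graphs with $\rho_0\le\rho\le\frac12$ and $t\ge N^a$ for infinitely many $N$. Theorem~\ref{thm:reduction} with $n=\lceil N^{\rho_0^{-C}}\rceil$ gives $(ii)$.
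\end{proof}

\section{Denser Ruzsa--Szemer\'edi Graphs}\label{sec:rs}

In this section, $O(\cdot)$ and $\Omega(\cdot)$ hide absolute constants.

\subsection{High-Level Overview of the Construction}

We construct a set $\mathcal U$ of \emph{messages}, a random \emph{seed} $x$, a finite set $\mathcal Y$, and for each $u\in\mathcal U$ an output $f_u(x)\in\mathcal Y$. Only $|\mathcal Y|$ must be small, since we will sample the seeds. The following lemma states what we need.

\begin{lemma}\label{lem:seeds}
Suppose that for each $q\in\mathcal U$ there are a set of seeds $\mathcal A_q$ and a set $\mathcal B_q\subseteq\mathcal Y$ such that:
\begin{enumerate}[label=$(\roman*)$,itemsep=0pt]
\item $\Pr[x\in\mathcal A_q]=\Omega(\eta)$, and $f_q(x)\in\mathcal B_q$ for all $x\in\mathcal A_q$.
\item $f_u(x)\notin\mathcal B_q$ for all $x\in\mathcal A_q$ and all $u\ne q$.
\item The density of $f_q(x)$ with respect to the uniform distribution on $\mathcal Y$ has second moment $O(1)$.
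\end{enumerate}
Then there is an RS graph on $2|\mathcal Y|$ vertices with $\Omega(\eta^2|\mathcal U|)$ induced matchings, each of size $\Omega(\eta^2|\mathcal Y|)$.
\end{lemma}

\begin{proof}
The left side consists of $|\mathcal Y|$ independent seeds, and the right side is $\mathcal Y$. For each $q$ and $y$, if some sampled seed $x\in\mathcal A_q$ has $f_q(x)=y$, put one such edge $(x,y)$ into the matching $M_q$. By $(i)$ and $(ii)$, no edge of $M_u$ with $u\ne q$ has both endpoints covered by $M_q$. So the matchings are disjoint and induced.

Let $g(y)=|\mathcal Y|\Pr[x\in\mathcal A_q,\ f_q(x)=y]$. Then $y$ is matched with probability at least $1-e^{-g(y)}\ge\frac12\min(g(y),1)$. For uniform $y$, Cauchy--Schwarz applied to $g=\min(g,1)\max(g,1)$ gives
\[
\Omega(\eta^2)=(\E g)^2\le\E[\min(g,1)]\cdot(1+\E g^2).
\]
By $(iii)$, $\E|M_q|=\Omega(\eta^2|\mathcal Y|)$. Fix a sample for which the average of $|M_q|$ over $q$ is this large. Keep the matchings of at least half the average size, and trim them to a common size.
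\end{proof}

The output will consist of registers placed on the nodes of a tree. Section~\ref{sec:hiding} proves $(iii)$, and Section~\ref{sec:sound} proves the inequality behind $(ii)$.

\subsection{The Formal Construction}

\paragraph{Parameters.} Let $M$ be a sufficiently large power of two and let $A=2^{40\log^*M}$. Set $T_0=M$. Let $T_j$ be the least power of two that is at least $\log T_{j-1}$, for as long as this value is at least $A$. Let $h$ be the last index so obtained, and set $T_{h+1}=1$. Then
\[
1\le h\le2\log^*M,\qquad \log T_h<A,\qquad T_j\le\sqrt{T_{j-1}}\quad(1\le j\le h+1).
\]

\paragraph{The tree.} The root is at level $0$. A node at level $j-1$ has $d_j$ children, where $d_1=M$ and $d_j=8T_{j-1}/T_j$ for $2\le j\le h+1$. Note that $d_j\ge\sqrt{T_{j-1}}$. The number $K_j$ of nodes at level $j\ge1$ satisfies $K_jT_j=8^{j-1}MT_1$, and $K_0=1$.

\paragraph{Labels.} A message $u$ consists of $T_1$ rows of $M/8$ signs each, so $|\mathcal U|=2^{MT_1/8}$. It gives every node $i$ at level $j\ge1$ labels $u(i,1),\dots,u(i,T_j)\in\{\pm1\}$, using the encodings of Proposition~\ref{prop:code}:
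\begin{itemize}[itemsep=0pt]
\item The $\tau$-th labels of the level-$1$ nodes form the encoding of the $\tau$-th row.
\item The labels of a node at level $j\in[h]$ are split into $T_{j+1}$ consecutive blocks of equal length. The $\tau$-th labels of its children form the encoding of the $\tau$-th block.
\end{itemize}

\paragraph{Marks.} Put $m_j=T_j^3/\sqrt{K_j}$ for $1\le j\le h+1$. For $j\in[h]$, put $\beta_j=T_j^{-10}$ and $\theta_j=m_j/\beta_j$. Let $\theta_0=1$ and $\theta_{h+1}=\beta_{h+1}=0$, and put $\alpha_j=m_j/\theta_{j-1}$. Explicitly,
\[
\alpha_1=T_1^3/\sqrt M,\qquad \alpha_{j+1}=\beta_j\,(T_{j+1}/T_j)^3/\sqrt{d_{j+1}} .
\]
Hence
\begin{equation}\label{eq:params}
T_{j-1}^{-14}\le\alpha_j\le A^{-10}\quad(j\in[h+1]),\qquad \alpha_j,\alpha_{j+1}\le\beta_j\le A^{-10}\quad(j\in[h]).
\end{equation}
Each node at level $j$ is \emph{marked} independently with probability $\theta_j$. For a node $i$ at level $j\ge1$, set
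\[
\kappa_i=\alpha_j\one[\text{the parent of $i$ is marked}]-\beta_j\one[i\text{ is marked}].
\]
The parameters were chosen so that $\E\kappa_i=0$ at levels $1,\dots,h$, and $\E\kappa_i=m_{h+1}$ at level $h+1$.

\paragraph{Registers.} The seed $x$ consists of the marks and of independent uniform values $\xi_i\in\mathbb R/\mathbb Z$, one for each non-root node. The \emph{run on $u$} does the following at each node $i$ of level $j$. For $\tau=1,\dots,T_j$ in order, it performs the step
\begin{equation}\label{eq:step}
\xi_i\leftarrow\xi_i+A^{-\tau}\,\kappa_i\,u(i,\tau)\cos(2\pi A^\tau\xi_i).
\end{equation}
It then rounds $\xi_i$ down to a multiple $y_i$ of $A^{-(T_j+w_j)}$, where $w_j$ is the least integer with $A^{-w_j}\le\alpha_j/A$. The output is $f_u(x)=(y_i)_i$, and $\mathcal Y$ is the product of these grids.

By \eqref{eq:params}, a register at level $j$ takes at most $(T_j+2)\log A+14\log T_{j-1}=O(AT_j)$ bits. Therefore
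\begin{equation}\label{eq:size}
\log|\mathcal Y|=O(A\,8^h)\cdot MT_1=2^{O(\log^*M)}\log|\mathcal U|.
\end{equation}

\paragraph{Tests.} For $q\in\mathcal U$, $j\in[h+1]$ and $\tau\in[T_j]$, define
\[
\Phi^q_{j,\tau}(y)=\sum_{i\text{ at level }j}q(i,\tau)\sin(2\pi A^\tau y_i).
\]
For uniform $y\in\mathcal Y$, this has mean $0$ and variance at most $K_j$. We call $y$ \emph{$q$-typical} if $|\Phi^q_{j,\tau}(y)|\le m_jK_j/A$ for all $j\in[h]$ and $\tau\in[T_j]$. The last level is not part of this condition.

\subsection{The Output Is Close to Uniform}\label{sec:hiding}

For an array $v=(v(i,\tau))$, let $g_v$ be the joint density of the unrounded registers after the steps \eqref{eq:step}, with $v(i,\tau)$ in place of $\kappa_iu(i,\tau)$. Define
\[
L_v(\xi)=2\pi\sum_{i,\tau}v(i,\tau)\sin(2\pi A^\tau\xi_i).
\]

\begin{claim}\label{cl:density}
If all entries of $v$ are at most $\frac1{100}$ in absolute value, then $g_v\le e^{O(\|v\|_1)}$. If $\|v\|_1\le\frac1{100}$, then $g_v=1+L_v+O(\|v\|_1^2)$ pointwise.
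\end{claim}

\begin{proof}
Each step is a diffeomorphism of the circle. So $g_v$ is the product, over all $i$ and $\tau$, of
\[
\big(1-2\pi v(i,\tau)\sin(2\pi A^\tau\xi_i^{(\tau)})\big)^{-1},
\]
where $\xi_i^{(\tau)}$ is the value just before step $\tau$. This gives the first bound. Steps $\tau$ and later change $A^\tau\xi_i$ by at most $\|v\|_1$ in total. Replacing $\xi^{(\tau)}_i$ by the final value and expanding the product gives the second.
\end{proof}

\begin{lemma}\label{lem:hiding}
For every $u$, the density of $f_u(x)$ with respect to the uniform distribution on $\mathcal Y$ has second moment $O(1)$.
\end{lemma}

\begin{proof}
Rounding averages the density, so it suffices to treat the unrounded registers. The subtrees of the $M$ level-$1$ nodes are independent. We show that the density $g$ of one subtree satisfies $\|g-1\|_2=O(M^{-1/2})$. The total second moment is then $(1+O(1/M))^M=O(1)$.

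If the marked nodes of the subtree form the set $\mathcal S$, then its array is $v^0+\sum_{e\in\mathcal S}v^e$. Here $v^0$ is caused by the mark on the root of the whole tree. It touches only the top node of the subtree, and $\|v^0\|_1=\alpha_1T_1=M^{-1/2+o(1)}$. For $e$ at level $j\in[h]$, the array $v^e$ touches only $e$ and its children, and by \eqref{eq:params},
\[
\|v^e\|_1=T_j\beta_j+d_{j+1}T_{j+1}\alpha_{j+1}\le9T_j^{-9}.
\]

Write $\theta_e$ for the probability that $e$ is marked, and let $\Theta=\sum_e\theta_e$. The subtree has $M^{o(1)}$ nodes, so $\Theta\le M^{-1/2+o(1)}$. By Claim~\ref{cl:density}, the sets with $|\mathcal S|\ge2$ contribute at most $\sum_{k\ge2}\Theta^ke^{O(k)}/k!=O(\Theta^2)$ to $g$. The empty set has probability $1-\Theta+O(\Theta^2)$, and $\{e\}$ has probability $\theta_e(1-O(\Theta))$.

For each $e$ at level $j\in[h]$, we can write
\[
g_{v^0+v^e}=1+L_{v^e}+R_e+O(M^{-1/2+o(1)}),
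\]
where $R_e$ has mean zero, depends only on the registers of $e$ and its children, and satisfies $|R_e|=O(T_j^{-18})$. Indeed, if $e$ is the top node, take $R_e=g_{v^0+v^e}-1-L_{v^0+v^e}$. Otherwise $g_{v^0+v^e}=g_{v^0}g_{v^e}$, and we take $R_e=g_{v^e}-1-L_{v^e}$. Summing over $\mathcal S$ gives
\[
g=1+L_{\bar v}+\sum_e\theta_eR_e+O(M^{-1+o(1)}),\qquad\text{where }\bar v=v^0+\sum_e\theta_ev^e .
\]

The array $\bar v$ is the expected array. It vanishes at levels $1,\dots,h$ and has entries $\pm m_{h+1}$ at level $h+1$. Thus $\|L_{\bar v}\|_2=O(m_{h+1}\sqrt{K_{h+1}/M})=O(M^{-1/2})$.

The functions $R_e$ at one level depend on disjoint registers, so they are orthogonal. Level $j$ therefore contributes $O(\theta_j\sqrt{K_j/M}\,T_j^{-18})=O(T_j^{-5}M^{-1/2})$ to the norm. Since $T_j\ge A\ge h$, these contributions sum to $O(M^{-1/2})$.
\end{proof}

\subsection{Wrong Messages Are Detected}\label{sec:sound}

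Fix $q$. A node at level $j-1$ is \emph{flat at step $\tau$} if, just before step $\tau$ of the run on $q$, more than an eighth of its children $i$ have $|\cos(2\pi A^\tau\xi_i)|<\frac1{50}$. A seed is \emph{$q$-regular} if:
\begin{enumerate}[label=(R\arabic*),itemsep=0pt]
\item for each $j\in[h]$, at most $2\theta_jK_j$ nodes at level $j$ are marked; and
\item for each $j\in[h+1]$ and $\tau\in[T_j]$, at most $\theta_{j-1}K_{j-1}/A$ marked nodes at level $j-1$ are flat at step $\tau$.
\end{enumerate}

\begin{claim}\label{cl:regular}
With probability $1-o(1)$, the seed $x$ is $q$-regular and $f_q(x)$ is $q$-typical.
\end{claim}

\begin{proof}
Condition (R1) follows from a Chernoff bound, since $\theta_jK_j\ge\sqrt M$.

Given the marks, the registers are independent, and by Claim~\ref{cl:density} each has density at most $2$ before every step. So each child has a small cosine with probability at most $1/16$. By Hoeffding's inequality, a node at level $j-1$ is flat at a given step with probability at most $e^{-d_j/128}$. By Markov's inequality, (R2) fails at level $j$ with probability at most
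\[
AT_je^{-d_j/128}\le T_{j-1}^2e^{-\sqrt{T_{j-1}}/128}\le1/A,
\]
and $(h+1)/A=o(1)$.

Finally, $m_jK_j=T_j^3\sqrt{K_j}$. By Chebyshev's inequality, a uniform $y$ fails to be typical with probability at most $\sum_{j\in[h]}T_jA^2/T_j^6=o(1)$. Lemma~\ref{lem:hiding} and Cauchy--Schwarz transfer this to $f_q(x)$.
\end{proof}

\begin{lemma}\label{lem:sound}
Let $\eta=2^{-15(h+1)}$. Suppose that $x$ is $q$-regular, $u\ne q$, and both $f_q(x)$ and $f_u(x)$ are $q$-typical. Then
\[
\Phi^q_{h+1,1}(f_q(x))-\Phi^q_{h+1,1}(f_u(x))>\eta\sqrt{K_{h+1}} .
\]
\end{lemma}

\begin{proof}
Let $\tau_1$ be the first row in which $u$ and $q$ differ, and let $\tau_{j+1}$ be the index of the block containing $\tau_j$. Call a node $i$ at level $j\ge1$ \emph{wrong} if $u(i,\tau_j)\ne q(i,\tau_j)$, and call the root wrong. The definition of the labels gives two facts:
\begin{enumerate}[label=(\alph*),itemsep=0pt]
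\item At level $j$, the labels of $u$ and $q$ agree at all steps before $\tau_j$.
\item At least a quarter of the children of a wrong node are wrong.
\end{enumerate}
For $0\le j\le h$, define $\delta_j$ so that $\delta_j\theta_jK_j$ nodes at level $j$ are both marked and wrong. Thus $\delta_0=1$. Set $\delta_{h+1}=0$.

Fix $j\in[h+1]$ and write $\tau=\tau_j$. By (a), each register $i$ at level $j$ has the same value in both runs just before step $\tau$. Let $z_i$ be $A^\tau$ times that value. Let
\[
\bar\kappa_i=\alpha_j\one[\text{the parent of $i$ is marked}]+\beta_j\one[i\text{ is marked}].
\]
If $\bar\kappa_i=0$, the two runs give the same $y_i$. Otherwise $\alpha_j\le\bar\kappa_i\le1/A$ by \eqref{eq:params}. In that case, the later steps and the rounding change $A^\tau\xi_i$ by $O(\bar\kappa_i/A)$. Taylor's theorem then shows that the run on $u$ has
\[
\sin(2\pi A^\tau y_i)=\sin(2\pi z_i)+2\pi\kappa_i\,u(i,\tau)\cos^2(2\pi z_i)+O(\bar\kappa_i/A),
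\]
and likewise for $q$. By (R1), $\sum_i\bar\kappa_i\le4m_jK_j$. Hence
\begin{equation}\label{eq:diff}
\Delta_j:=\Phi^q_{j,\tau}(f_q(x))-\Phi^q_{j,\tau}(f_u(x))=4\pi\sum_{i\text{ wrong}}\kappa_i\cos^2(2\pi z_i)+O(m_jK_j/A).
\end{equation}

We bound the positive and negative terms of this sum separately. By (R2), at least $(\delta_{j-1}-1/A)\theta_{j-1}K_{j-1}$ nodes at level $j-1$ are marked, wrong and not flat at step $\tau$. By (b), each of them has at least $d_j/8$ wrong children with $\cos^2(2\pi z_i)\ge1/2500$. Since $\alpha_jd_j\theta_{j-1}K_{j-1}=m_jK_j$, the terms coming from marked parents sum to at least $(\delta_{j-1}-1/A)m_jK_j/20000$. The terms coming from marked nodes at level $j$ subtract at most $\beta_j\delta_j\theta_jK_j=\delta_jm_jK_j$. So \eqref{eq:diff} gives
\begin{equation}\label{eq:rec}
\frac{\Delta_j}{4\pi m_jK_j}\ge\frac{\delta_{j-1}}{20000}-\delta_j-O(1/A).
\end{equation}

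For $j\le h$, typicality makes the left side of \eqref{eq:rec} at most $O(1/A)$. Thus $\delta_j\ge\delta_{j-1}/20000-O(1/A)$. Now $\frac1{20000}>2^{-15}+2^{-16}$. Also, $h\le2\log^*M$ and the choice of $A$ make the error term smaller than $2^{-15h-16}$. Induction gives $\delta_j\ge2^{-15j}$ for all $j\le h$.

For $j=h+1$, we have $\delta_{h+1}=0$ and $m_{h+1}K_{h+1}=\sqrt{K_{h+1}}$. Then \eqref{eq:rec} yields $\Delta_{h+1}\ge4\pi\eta\sqrt{K_{h+1}}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rs}]
Let $M$ be the least power of two with $M\log M\ge16m$. Then $2m\le\log|\mathcal U|=O(m)$.

Fix $q$. By Chebyshev's inequality, Lemma~\ref{lem:hiding} and Cauchy--Schwarz, $|\Phi^q_{h+1,1}(f_q(x))|=O(\sqrt{K_{h+1}})$ with probability at least $3/4$. Split this range into $O(1/\eta)$ intervals of length $\eta\sqrt{K_{h+1}}$. By Claim~\ref{cl:regular}, we can choose one of them, $I_q$, so that the sets
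\[
\mathcal B_q=\{y:\ y\text{ is $q$-typical},\ \Phi^q_{h+1,1}(y)\in I_q\},\qquad
\mathcal A_q=\{x:\ x\text{ is $q$-regular},\ f_q(x)\in\mathcal B_q\}
\]
satisfy $\Pr[x\in\mathcal A_q]=\Omega(\eta)$. This is condition $(i)$ of Lemma~\ref{lem:seeds}. Lemma~\ref{lem:sound} gives condition $(ii)$, and Lemma~\ref{lem:hiding} gives condition $(iii)$.

Since $\eta=2^{-O(\log^*m)}$, the resulting graph has $\Omega(\eta^2)\,2^{2m}\ge2^m$ matchings. After trimming, $2^{-O(\log^*m)}\le\rho\le\frac12$. The bound on $N$ is \eqref{eq:size}.
\end{proof}

\section{Conclusion \& Open Problems}

We showed that every RS graph with large induced matchings gives a streaming lower bound at the optimal ratio $\frac12$. With a new construction, this raises the space needed to beat greedy to $n^{1+2^{-O(\log^*n)}}$. Any further improvement of RS graphs with linear-size matchings now transfers to this problem.

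Our construction loses a constant factor at each of its $O(\log^*n)$ levels, both in the length of the encoding and in the fraction of wrong samples. We were not able to remove this loss, which leaves the following question.

\begin{open}
Does every single-pass $(\frac12+\epsilon)$-approximation algorithm need $n^{1+\Omega_\epsilon(1)}$ space?
\end{open}

Our lower bound concerns space, and a dynamic algorithm may store the whole graph. The question of \cite{BK22} therefore needs a different argument.

\begin{open}
Under a standard hardness assumption, does maintaining a $(\frac12+\epsilon)$-approximate matching require $n^{\Omega_\epsilon(1)}$ update time?
\end{open}

\end{document}
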